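\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
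\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Wext}{W_{\mathrm{ext}}}

\begin{document}
\title[Equivalences of symplectic reflection algebras]{Morita and derived equivalences of symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify symplectic reflection algebras (with $t=1$) up to derived equivalence and up to isomorphism, for all finite subgroups $\Gamma\le Sp(V)$ and all parameters. The derived category determines the pair $(V,\Gamma)$, and it determines the parameter exactly up to an explicit extended affine Weyl group. We also show that two such algebras are Morita equivalent if and only if, after a linear change of variables, they are linked by an invertible Harish-Chandra bimodule. We obtain explicit Morita classifications of all simple symplectic reflection algebras and of all rational Cherednik algebras of type A. In particular, a conjecture of Berest, Etingof and Ginzburg holds for every Coxeter group, once graph automorphisms are allowed. The proofs use reduction modulo large primes.
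\end{abstract}

\maketitle

\section{Introduction}

We begin with the definition of symplectic reflection algebras, which is due to Etingof and Ginzburg \cite{EG}. Let $(V,\omega)$ be a complex symplectic vector space of dimension $2d$ and let $\Gamma\le Sp(V)$ be a finite group. Write $S$ for the set of symplectic reflections in $\Gamma$, that is, of elements $s$ with $\operatorname{rk}(1-s)=2$. For $s\in S$, let $\omega_s$ be the form with radical $V^s$ that agrees with $\omega$ on $\im(1-s)$, and put $\omega_1=\omega$. A \emph{parameter} is a conjugation invariant function $c:S\cup\{1\}\to\C$ with $c(1)=1$. Parameters form an affine space $\cC$. The algebra $H_c$ is the quotient of $T(V)\#\Gamma$ by the relations
$$[u,v]=\sum_{s\in S\cup\{1\}}c(s)\,\omega_s(u,v)\,s,\qquad u,v\in V.$$
It is filtered, with $\gr H_c=\Sym(V)\#\Gamma$. We denote by $0$ the parameter vanishing on $S$, so that $H_0=A(V)\#\Gamma$, where $A(V)$ is the Weyl algebra. The spherical subalgebra is $B_c=eH_ce$, where $e\in\C\Gamma$ is the averaging idempotent. The parameter $c$ is called spherical if $H_ceH_c=H_c$.

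The Morita classification of these algebras has been known only for special groups. Hodges \cite{H} settled the case $\Gamma=\Z/2\le SL_2(\C)$. Berest, Etingof and Ginzburg conjectured an answer for Coxeter groups \cite[Conjecture 8.12]{BEG1}, and proved it for $S_n$ and transcendental parameters \cite{BEG2}. Tikaradze treated very generic parameters for $\dim V=2$ in \cite{T1}. In \cite{T2} he solved the problem for products of finite subgroups of $SL_2(\C)$, and for $S_n$ at certain rational parameters with denominators prime to $n!$. As for constructing equivalences, Crawley-Boevey and Holland \cite{CBH} found reflection functors for $\dim V=2$, and Losev \cite{L3} found derived equivalences for every $\Gamma$.

To state our results we need three groups acting on $\cC$.

The first is the normalizer $N$ of $\Gamma$ in $Sp(V)$. It acts through a finite quotient, and $g\in N$ defines an isomorphism $H_c\to H_{gc}$.

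The second is the lattice $\Lambda$ of restrictions to $S\cup\{1\}$ of virtual characters of $\Gamma$ of degree zero. It acts by translations.

The third is the Namikawa--Weyl group $W$ \cite{N}. Let $\Gamma_1,\dots,\Gamma_m$ represent the conjugacy classes of pointwise stabilizers of the subspaces $V^s$, $s\in S$. Each $\Gamma_i$ is a subgroup of $SL(V_i)$ for a plane $V_i\subset V$. A parameter is the same as a collection of $N_\Gamma(\Gamma_i)$-invariant functions on the groups $\Gamma_i$, each equal to $1$ at the identity. The Weyl group $W(\Gamma_i)$ given by the McKay correspondence acts on class functions on $\Gamma_i$. It is generated by the reflections
$$f\mapsto f-\langle f,\tau\rangle\,(2-V_i)\tau,$$
where $\tau$ runs over the nontrivial irreducible characters. Let $W_i\le W(\Gamma_i)$ consist of the elements commuting with the action of $N_\Gamma(\Gamma_i)$. Then $W=\prod_iW_i$.

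Let $\Wext$ be the group of affine transformations of $\cC$ generated by $N$, $\Lambda$ and $W$. All isomorphisms and equivalences below are linear over the base field. Our main result is as follows.

\begin{theorem}\label{main}
If symplectic reflection algebras of two pairs $(V,\Gamma)$ and $(V',\Gamma')$ are derived equivalent, then some linear symplectic isomorphism $V\to V'$ carries $\Gamma$ to $\Gamma'$. For any pair $(V,\Gamma)$ and any $c,c'\in\cC$ the following hold.
\begin{enumerate}
\item $H_c$ and $H_{c'}$ are derived equivalent if and only if $c'\in\Wext\, c$.
\item $H_c$ and $H_{c'}$ are Morita equivalent if and only if, for some $g\in N$, there is an invertible Harish-Chandra $H_{c'}$-$H_{gc}$-bimodule.
\item If $H_c$ is simple, then $H_c$ and $H_{c'}$ are Morita equivalent if and only if $c'\in\Wext\, c$.
\end{enumerate}
\end{theorem}

Harish-Chandra bimodules are recalled in Definition \ref{HC}. The ``if'' direction of (1) is essentially Losev's theorem. For products of subgroups of $SL_2(\C)$, every element of $\Wext$ is realized by a Morita equivalence, so (1) contains the main theorem of \cite{T2}. The isomorphism problem has a similar answer. Here $\Gamma^*$ is the group of linear characters of $\Gamma$.

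\begin{theorem}\label{iso}
We have $H_c\cong H_{c'}$ if and only if $c'=\chi\cdot gc$ for some $\chi\in\Gamma^*$ and $g\in N$. If $c$ and $c'$ are spherical, then $B_c\cong B_{c'}$ if and only if $c'=wgc$ for some $w\in W$ and $g\in N$.
\end{theorem}

For Coxeter groups, Theorem \ref{main} proves the conjecture of Berest, Etingof and Ginzburg, with a necessary correction for graph automorphisms (Corollary \ref{cox}). For $S_n$ we can treat all parameters. Write $\sH_\kappa=H_c$, where $\kappa=-c(s)/2$ is the usual Cherednik parameter.

\begin{theorem}\label{typeA}
Let $\Gamma=S_n$, $n\ge2$. The algebras $\sH_\kappa$ and $\sH_{\kappa'}$ are derived equivalent if and only if $\kappa'\in\pm\kappa+\Z$. The same condition characterizes Morita equivalence, unless $\kappa$ is rational with denominator $l$ and $3\le l\le n$. In that case they are Morita equivalent if and only if $\kappa'$ is rational and $|\kappa'|-|\kappa|\in\Z$.
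\end{theorem}

For example, for $n\geq 3$ the algebras $\sH_{1/3}$ and $\sH_{2/3}$ are derived equivalent but not Morita equivalent. So the simplicity assumption in Theorem \ref{main}(3) cannot be dropped. For a general group and a non-simple $H_c$, part (2) reduces the Morita problem to testing finitely many bimodules for invertibility (Remark \ref{finite}). We do not have a numerical rule for the outcome of this test.

The plan of the proof comes from \cite{T2}: reduce modulo $p$, translate both parameters to $0$, and study the action on $K_0$ of the resulting autoequivalence of $H_0$. In general the translations are only derived equivalences, so we have to control derived autoequivalences of $H_0$. We do this at the codimension two strata of the spectrum of the center. Part (2) needs a further ingredient, the rigidity of tilting complexes.

\section{Translation functors and their action on $K_0$}

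By Rickard's theorems \cite{R1,R2}, any derived equivalence between our algebras can be replaced by a two-sided tilting complex with the same action on objects. From now on a derived equivalence means such a complex $F$. We write $h(F)$ for the direct sum of the cohomology of a complex. A derived equivalence induces an isomorphism $Z(F)$ of centers, and $Z(F)(z)\,m=mz$ for $m\in h(F)$.

Let $K(\Gamma)$ be the representation ring of $\Gamma$. We write $1,\reg\in K(\Gamma)$ for the trivial and regular representations, and $\deg:K(\Gamma)\to\Z$, $\det:K(\Gamma)\to\Gamma^*$ for the degree and the determinant. By Quillen's theorem, $\tau\mapsto H_c\otimes_\Gamma\tau$ identifies $K(\Gamma)$ with $K_0(H_c)$. The class of a module $M$ equals the class of $\gr M$ in $K_0(\Sym(V)\#\Gamma)=K(\Gamma)$. For $y\in K(\Gamma)$ put
$$\pi(y)(s)=\operatorname{tr}_y(s^{-1}),\qquad s\in S\cup\{1\}.$$
Thus $\Lambda=\pi(\ker\deg)$, and $\pi(y)$ records the degree of $y$ and its restrictions to all $\Gamma_i$.

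We extend elements of $\Wext$ linearly to all class functions on $S\cup\{1\}$. The translation by $\xi\in\Lambda$ becomes $t_\xi(f)=f+f(1)\xi$. Note that $W$ and $N$ fix $\pi(1)$. We say that $F$ \emph{induces} $\gamma\in\Wext$ if $\pi\circ K_0(F)=\gamma\circ\pi$. Such a $\gamma$ is unique, because $\pi$ is surjective after tensoring with $\C$.

Inducing from $\Gamma_i$ to $\Gamma$ shows that
\begin{equation}\label{span}
\Lambda\otimes\mathbb Q=\bigoplus_i\big(\ker(\deg:K(\Gamma_i)\to\Z)\otimes\mathbb Q\big)^{N_\Gamma(\Gamma_i)}.
\end{equation}

\begin{defin}[\cite{L1}]\label{HC}
For homogeneous $z\in\Sym(V)^\Gamma$, let $\tilde z$ denote its symmetrization in $H_c$ or $H_{c'}$. An $H_{c'}$-$H_c$-bimodule $M$ is \emph{Harish-Chandra} if it has a bimodule filtration such that $\gr M$ is finitely generated over $\Sym(V)^\Gamma$ and $\tilde zm-m\tilde z\in M_{\le j+\deg z-2}$ for all $z$ and all $m\in M_{\le j}$.
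\end{defin}

Tensor products and duals of Harish-Chandra bimodules are Harish-Chandra for the induced filtrations. We will keep track of parameters by means of Hattori--Stallings traces, which were used for this purpose in \cite{H,BEG2}.

\begin{lemma}\label{trace}
Let $\dim V=2$. The Hattori--Stallings trace of $y\in K(\Gamma)\otimes\C$ vanishes in $HH_0(H_c)$ if and only if $\pi(y)\in\C c$.
\end{lemma}

\begin{proof}
The trace of $y$ is the class of $|\Gamma|^{-1}\sum_s\pi(y)(s)s$, and $\sum_sc(s)s$ is a commutator. So it suffices to show that the nontrivial conjugacy classes of $\Gamma$ are linearly independent in $HH_0(H_c)$.

The spectral sequence of the filtration starts from
$$HH_*(\Sym(V)\#\Gamma)=\Omega^*(V)^\Gamma\oplus C,$$
where $C$ lies in homological degree $0$ and has the nontrivial conjugacy classes as a basis. For the first nonzero differential, $C$ is a subcomplex and the quotient is the Brylinski complex $\Omega^*(V)^\Gamma$. The latter is the de Rham complex with reversed grading, so its homology is $\C$ in degree $2$. The next page is therefore $C$ in degree $0$ and $\C$ in degree $2$, and the sequence degenerates.
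\end{proof}

\begin{lemma}\label{period}
Let $F$ be a bounded complex of $H_{c'}$-$H_c$-bimodules with Harish-Chandra cohomology. If $F$ induces $t_\xi$, then $c'=c+\xi$.
\end{lemma}

\begin{proof}
Fix $i$ and a point $b\in V$ with stabilizer $\Gamma_i$. Let $\underline H_c$ be the algebra of $(V_i,\Gamma_i)$ with parameter $c|_{\Gamma_i}$. We use the restriction functor of \cite[Section 3]{L1}. It sends a Harish-Chandra $H_{c'}$-$H_c$-bimodule $M$ to a Harish-Chandra $\underline H_{c'}$-$\underline H_c$-bimodule $M_\dagger$. By its construction, the $(b,b)$-component of the completion of $\gr M$ is the completion of $\gr M_\dagger\otimes\C[V^{\Gamma_i}]$. Completion at $b$ induces the restriction map $K(\Gamma)\to K(\Gamma_i)$. Hence
$$(K_0(M)y)|_{\Gamma_i}=K_0(M_\dagger)(y|_{\Gamma_i}).$$
Since $M_\dagger$ is perfect as a left module, it induces a map on $HH_0$ compatible with traces. By Lemma \ref{trace}, $K_0(M_\dagger)$ sends $c|_{\Gamma_i}$ to a multiple of $c'|_{\Gamma_i}$.

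Choose $y\in K(\Gamma)\otimes\C$ with $\pi(y)=c$ and take the alternating sum over the cohomology of $F$. We find that $(c+\xi)|_{\Gamma_i}$ is a multiple of $c'|_{\Gamma_i}$. Both functions equal $1$ at the identity, so they coincide.
\end{proof}

Next we recall Losev's equivalences \cite[Theorems 1.2 and 1.3]{L3}. Let $X\to V/\Gamma$ be a $\mathbb Q$-factorial terminalization. There is a coherent sheaf $\cP$ on $X$, locally free on the smooth locus $X^\circ$, with
$$R\End(\cP)=\Sym(V)\#\Gamma,\qquad e\cP=\cO_X.$$
For every $c$ there are filtered quantizations $\cD_c$ of $\cO_X$ and $\cP_c$ of $\cP$ such that $R\Gamma(\cP_c\otimes_{\cD_c}-)$ is an equivalence from $D^b(\operatorname{Coh}\cD_c)$ to $D^b(H_c\text{-mod})$. It takes the dual $\cP_c^*$ to $H_c$. Finally, a line bundle $L$ on $X^\circ$ quantizes to a $\cD_{c'}$-$\cD_c$-bimodule $L_c$, for a suitable $c'$, and tensoring with $L_c$ is an equivalence.

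The resulting derived equivalence from $H_c$ to $H_{c'}$ is
$$T_L=R\Gamma(X,\mathcal K),\qquad \mathcal K=\cP_{c'}\otimes L_c\otimes\cP_c^*.$$
The sheaf $\gr\mathcal K$ is coherent and restricts to $\cP\otimes L\otimes\cP^*$ on $X^\circ$. As $X$ is projective over $V/\Gamma$, the spectral sequence of the filtration shows that $T_L$ has Harish-Chandra cohomology, and that $K_0(T_L)$ can be computed from $R\Gamma(X,\gr\mathcal K)$.

Put $J=\ker\pi\cap\ker\det\subset K(\Gamma)$.

\begin{prop}\label{transl}
For every $c\in\cC$ and every $x\in K(\Gamma)$ of degree zero, there is a derived equivalence $T_x$ from $H_c$ to $H_{c+\pi(x)}$ with Harish-Chandra cohomology such that
\begin{equation}\label{Tx}
K_0(T_x)y\equiv y+(\deg y)\,x \pmod J\qquad\text{for all }y\in K(\Gamma).
\end{equation}
\end{prop}

\begin{proof}
For $y\in K(\Gamma)$ let $\cP_y^*=\cP^*\otimes_\Gamma y$, a virtual bundle of rank $\deg y$ on $X^\circ$. Put $L=\det\cP^*_x$ and $T_x=T_L$. Set $y'=y+(\deg y)x$. Then $L\otimes\cP_y^*$ and $\cP^*_{y'}$ have the same rank and the same determinant. The smooth locus of $V/\Gamma$ has Picard group $\Gamma^*$, and restricting to it shows that $K_0(T_x)y$ and $y'$ have the same degree and determinant.

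Let $b\in V$ have stabilizer $\Gamma_i$, and let $\hat X$ be the base change of $X$ to the completed local ring at the image of $b$. This is the minimal resolution of a Kleinian singularity times a formal disc. A class in $K_0(\hat X)$ is determined by its rank and determinant \cite{GSV}, \cite[Section 3]{VdB}. So $L\otimes\cP^*_y$ and $\cP^*_{y'}$ have the same class there. Applying $R\Gamma(\hat X,\cP\otimes-)$ gives $(K_0(T_x)y)|_{\Gamma_i}=y'|_{\Gamma_i}$. This proves \eqref{Tx}. In particular $T_x$ induces $t_{\pi(x)}$, and Lemma \ref{period} shows that $c'=c+\pi(x)$.
\end{proof}

\begin{remark}
Membership in $\Lambda$ cannot be tested on the groups $\Gamma_i$ separately. The group $Q_8\times_{\Z/2}D_8\le Sp_4(\C)$ has five classes of subgroups $\Gamma_i$, all of order two, and only $2^4$ linear characters. Taking determinants shows that $\Lambda$ is a proper sublattice of $(2\Z)^5$.
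\end{remark}

We now pass to positive characteristic. Call a finitely generated regular ring $R\subset\C$ \emph{large} if it contains $1/(2|\Gamma|)$ and the roots of unity of order $2|\Gamma|$, and if $V$, $\omega$, the irreducible representations of subgroups of $\Gamma$, and the parameters under discussion are defined over $R$. We enlarge $R$ whenever convenient. A map between centers \emph{preserves symbols} if every element and its image have the same leading term in $\Sym(V)\#\Gamma$.

\begin{lemma}\label{spread}
Let $H,H'$ be symplectic reflection algebras, and let $F$ be a bounded complex of $H'$-$H$-bimodules whose cohomology is finitely generated on each side. Then $F$ has a model $F_R$ over a large ring such that, for every homomorphism from $R$ to a field $\kk$, the complex $F_\kk=F_R\otimes_R^L\kk$ has the following properties.
\begin{enumerate}
\item The cohomology of $F_R$ and of $R\Hom_{H'_R}(F_R,H'_R)$ commutes with the base change to $\kk$, and $K_0(F_\kk)=K_0(F)$.
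\item $F_\kk$ is a derived equivalence, respectively an invertible bimodule, if and only if $F$ is.
\item If $F$ is a derived equivalence with Harish-Chandra cohomology, then $Z(F_\kk)$ preserves symbols.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $F$ by a bounded complex of finitely generated projective bimodules. It is defined over a large $R$. Finite generation of its cohomology on each side is expressed by finitely many identities, so we may assume that it holds over $R$. Then $F_R$ is perfect on each side.

The complex $F$ is a derived equivalence exactly when the cones of the two maps from $H$ and $H'$ to the one-sided derived endomorphisms of $F$ are acyclic. It is an invertible bimodule exactly when, in addition, $F$ and $R\Hom_{H'}(F,H')$ are concentrated in degree zero. All these complexes commute with derived base change, and their cohomology is finitely generated over $H_R$ or $H'_R$. By generic freeness we may assume that this cohomology is free over $R$. This gives (2) and the first part of (1). The statement on $K_0$ follows from $K_0(H_R)=K_0(R)\otimes K(\Gamma)$.

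For (3), spread out the filtration of $M=h(F)$ so that $\gr M_R$ is free over $R$. Then the left and right actions of $\Sym(V)^\Gamma$ on $\gr M_\kk$ agree. This action is faithful, since otherwise the image of $K_0(F_\kk)$ would consist of classes of degree zero. Let $z$ be central and $z'=Z(F_\kk)z$. Their symbols lie in $\Sym(V)^\Gamma$, and $z'm=mz$ on $M_\kk$. By faithfulness, the symbols have the same degree and are equal.
\end{proof}

\begin{prop}\label{modp}
There is a large ring $R$ with the following property. For every homomorphism $R\to\Fp$ and every $a\in\cC(\Fp)$, there are $x\in K(\Gamma)$ of degree zero with $a=0+\pi(x)$ in $\cC(\Fp)$, and a derived equivalence $U$ from $H_0$ to $H_a$ over $\overline{\mathbb F}_p$, such that $Z(U)$ preserves symbols and $K_0(U)$ satisfies \eqref{Tx}.
\end{prop}

\begin{proof}
Fix $x_0$ of degree zero. We claim that, after enlarging $R$, every geometric point $a$ of the scheme $\cC_R$ admits a derived equivalence from $H_a$ to $H_{a+\pi(x_0)}$ that preserves symbols and satisfies \eqref{Tx} for $x_0$.

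Let $C\subset\cC_R$ be an integral closed subscheme dominating $\Spec R$. An embedding of its function field into $\C$ over $R$ defines a complex parameter. Apply Proposition \ref{transl} and Lemma \ref{spread} to this parameter. We obtain the desired equivalences at all geometric points of $\Spec R'$, for some finitely generated domain $R'$ containing $\cO(C)$. The image of $\Spec R'$ contains a dense open subset of $C$. Closed subschemes whose components do not dominate $\Spec R$ are removed by inverting an element of $R$. The claim follows by noetherian induction.

Apply the claim to finitely many generators of $\ker\deg$ and to their negatives. The character table of $\Gamma$ reduces to an invertible matrix over $\Fp$, so $a=0+\pi(x)$ for some $x$ of degree zero. Write $x$ as a sum of the chosen elements and compose the corresponding equivalences.
\end{proof}

\section{The action of the derived Picard group on $K_0$}

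In this section we fix a homomorphism from a large ring to $\Fp$ and work over $\kk=\overline{\mathbb F}_p$. Thus $p\equiv1\pmod{2|\Gamma|}$. We identify representations over $\kk$ with complex ones. Put $A=A(V)\#\Gamma$.

The Weyl algebra $A(V)$ is Azumaya over its center $\cO=\kk[v^p:v\in V]$. Since $V$ is self-dual and defined over $\Fp$, we may identify $\Spec\cO$ with $V$ as a $\Gamma$-variety. The center of $A$ then has spectrum $Y=V/\Gamma$. The smooth locus $Y^\circ$ is the quotient of the open set $V^\circ$ on which $\Gamma$ acts freely, and $A$ is Azumaya over $Y^\circ$.

Over a commutative local ring, a minimal perfect complex with terms in two different degrees has a nonzero self-extension of positive degree. Hence every tilting complex over $A$ restricts on $Y^\circ$ to a shifted projective module, and every derived equivalence restricts to a shifted invertible bimodule.

The first lemma follows the covering argument in the proof of \cite[Theorem 3.2]{T2}.

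\begin{lemma}\label{lift}
Let $F$ be a derived equivalence from $A$ to $A'=A(V')\#\Gamma'$, where the ring is large for both pairs. Then $Z(F)$ is induced by an isomorphism of varieties $\psi:V\to V'$, and $\psi s=\sigma(s)\psi$ for all $s\in\Gamma$, for a group isomorphism $\sigma:\Gamma\to\Gamma'$. Moreover, $\sigma$ is induced by a linear symplectic isomorphism of the complex spaces $V$ and $V'$.
\end{lemma}

\begin{proof}
The complement of $V^\circ$ has codimension at least two. By purity, $V^\circ$ has no nontrivial connected Galois covers of degree prime to $p$. So the isomorphism $Y^\circ\cong Y'^\circ$ lifts to an isomorphism $V^\circ\cong V'^\circ$ which identifies the deck groups. It extends to $\psi:V\to V'$ by normality.

The differential of $\psi$ at the origin shows that $V\cong\sigma^*V'$ as representations. The same then holds over $\C$. Two invariant symplectic forms on $V$ differ by a self-adjoint operator commuting with $\Gamma$. A square root of this operator which is a polynomial in it carries one form to the other.
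\end{proof}

We call $\sigma$ the \emph{type} of $F$. It is defined up to an inner automorphism and is multiplicative in $F$. For each automorphism $\sigma$ of $\Gamma$ induced by $N$, we fix $g_\sigma\in N$ inducing it, and we assume that $g_\sigma$ is defined over our large ring.

\begin{lemma}\label{symb}
If $F$ is an autoequivalence of $A$ and $Z(Fg_\sigma^{-1})$ preserves symbols, then $F$ has type $\sigma$.
\end{lemma}

\begin{proof}
We may assume that $Z(F)$ preserves symbols. For $f\in\cO$ we have $|\Gamma|\deg f=\deg\prod_{s\in\Gamma}sf$, so $\psi$ preserves degrees of polynomials. Hence $\psi$ is affine. Its linear part induces the identity on $Y$, so it belongs to $\Gamma$.
\end{proof}

Let $b\in V$ have stabilizer $G$. Let $\hat\cO_b$ be the completion of $\cO$ at $b$, and put
$$\hat Z_b=\hat\cO_b^G,\qquad \cB_b=\hat\cO_b\#G,\qquad \hat Y_b^\circ=\text{the regular locus of }\Spec\hat Z_b.$$
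The equivariant splitting in the next lemma goes back to Bezrukavnikov and Kaledin \cite{BK}. We need its exact character.

\begin{lemma}\label{split}
The completion of $A$ at the image of $b$ is Morita equivalent to $\cB_b$ over $\hat Z_b$. Write $P\mapsto P_b$ for completion followed by this equivalence. On $K_0$ this functor is $y\mapsto\epsilon\cdot y|_G$, where $\epsilon\in K(G)$ has trivial determinant and character $s\mapsto p^{\frac12\dim V^s}$.
\end{lemma}

\begin{proof}
The completion of $A$ is a matrix algebra over $\hat A(V)_b\#G$, where $\hat A(V)_b=A(V)\otimes_\cO\hat\cO_b$. The simple $\hat A(V)_b$-module $E$ is a projective representation of $G$ of dimension $p^d\equiv1\pmod{|G|}$. So it has a unique linearization with trivial determinant. The projective cover $\mathcal E$ of $E$ over $\hat A(V)_b\#G$ is an equivariant splitting of $\hat A(V)_b$. The resulting Morita equivalence sends $\hat A(V)_b\otimes\tau$ to $\mathcal E^*\otimes\tau$. Thus $\epsilon=[E^*]$.

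For $s\in G$, choose a symplectic eigenbasis $u_j,v_j$ with eigenvalues $\zeta_j^{\pm1}$. Then $E=\bigotimes_j\kk[u_j]/(u_j^p-a_j)$, where $a_j=0$ if $\zeta_j\ne1$. The natural action of $s$ on this space has determinant $\prod_j\zeta_j^{p^d(p-1)/2}=1$, so it is the chosen linearization. Its Brauer character is $\prod_j(1+\zeta_j+\dots+\zeta_j^{p-1})=p^{\frac12\dim V^s}$.
\end{proof}

We will use that a derived equivalence is linear over the center and commutes with central base changes that are Tor-independent of the algebras \cite[Theorem 2.1]{R2}.

\begin{lemma}\label{local}
Let $\Theta$ be a $\hat Z_b$-linear derived autoequivalence of $\cB_b$, shifted so that it lies in degree zero over $\hat Y_b^\circ$. Over $\hat Y_b^\circ$ it is the tensor product with a character $\chi\in G^*$. Consequently $K_0(\Theta)$ preserves degrees, and
$$\det K_0(\Theta)y=\det y\cdot\chi^{\deg y}.$$
If $G=\Gamma_i$, then $K_0(\Theta)$ acts on classes of degree zero as an element of $W(\Gamma_i)$.
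\end{lemma}

\begin{proof}
Over $\hat Y^\circ_b$ the functor $M\mapsto eM$ is a Morita equivalence between $\cB_b$ and the structure sheaf. So $\Theta$ is given there by a line bundle, and $\Pic\hat Y^\circ_b=G^*$. The degree and determinant of a class are the rank and determinant of its restriction to $\hat Y^\circ_b$. This proves the first two assertions.

Let $G=\Gamma_i$. The algebra $\cB_b$ is flat over the central subring $\kk[[V^G]]$. Base change to its residue field gives a derived autoequivalence of $\kk[[V_i]]\#G$ with the same action on $K(G)$. It preserves complexes with cohomology of finite length, and the Euler form on them.

By the Koszul resolution, the simple module $\tau$ has class $(2-V_i)\tau$, and the Euler form on simple modules is the affine Cartan matrix. So these classes span the root lattice $\mathsf Q$ in the weight lattice $\mathsf P=\ker\deg$, and $K_0(\Theta)|_{\mathsf P}$ is an automorphism of the root system. The determinant identifies $\mathsf P/\mathsf Q$ with $G^*$, so $K_0(\Theta)$ acts trivially on $\mathsf P/\mathsf Q$. In every ADE type, nontrivial automorphisms of the Dynkin diagram act nontrivially on $\mathsf P/\mathsf Q$. Hence $K_0(\Theta)|_{\mathsf P}\in W(\Gamma_i)$.
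\end{proof}

The following theorem is the central step in the proof of Theorem \ref{main}.

\begin{theorem}\label{key}
Let $F$ be a derived autoequivalence of $A$ of trivial type, shifted so that it lies in degree zero over $Y^\circ$. Then $K_0(F)$ preserves degrees. With $x=K_0(F)1-1$, the following hold.
\begin{enumerate}
\item $\det K_0(F)y=\det y\cdot(\det x)^{\deg y}$ for all $y\in K(\Gamma)$.
\item $F$ induces $\gamma=t_{\pi(x)}w$ for some $w\in W$.
\item $\gamma(0)=0$ in $\cC(\Fp)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a $\Gamma$-equivariant lift $\psi$ of $Z(F)$. Let $b\in V$ have stabilizer $G$. Then $\psi(b)$ has the same stabilizer, and $\psi$ identifies $\cB_b$ with $\cB_{\psi(b)}$. Completing $F$, we get a $\hat Z_b$-linear derived autoequivalence $\Theta_b$ of $\cB_b$ such that
\begin{equation}\label{compl}
(FP)_{\psi(b)}\cong\psi_*\Theta_b(P_b)
\end{equation}
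for perfect complexes $P$. By Lemma \ref{split},
\begin{equation}\label{eps}
\epsilon\cdot(K_0(F)y)|_G=K_0(\Theta_b)(\epsilon\cdot y|_G).
\end{equation}
So $K_0(F)$ preserves degrees. Since $\det\epsilon=1$ and $\deg\epsilon\equiv1\pmod{|G|}$, multiplication by $\epsilon$ does not change determinants. Taking determinants in \eqref{eps} shows that the character attached to $\Theta_b$ in Lemma \ref{local} is $(\det x)|_G$. For $b=0$ we obtain (1).

Now let $G=\Gamma_i$. The character of $\epsilon$ equals $p^d$ at the identity and $p^{d-1}$ elsewhere. So $\epsilon$ acts by the scalar $p^{d-1}$ on classes of degree zero. By \eqref{eps} and Lemma \ref{local}, there is $w_i\in W(\Gamma_i)$ with
$$(K_0(F)y)|_{\Gamma_i}=w_i(y|_{\Gamma_i})\qquad\text{whenever }\deg y=0.$$
By \eqref{span}, $w_i$ preserves the space of $N_\Gamma(\Gamma_i)$-invariants in $\mathsf P\otimes\mathbb Q$. The normalizer acts by diagram automorphisms, so this space contains a regular vector, namely the sum of the fundamental weights. For $n\in N_\Gamma(\Gamma_i)$, the elements $w_i$ and $nw_in^{-1}$ agree on this vector and hence are equal. Thus $w_i\in W_i$. With $w=(w_i)$, the maps $\pi K_0(F)$ and $t_{\pi(x)}w\pi$ agree on classes of degree zero and on the class $1$. This proves (2).

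Finally, take $y=\reg$ in \eqref{eps}. We have $\epsilon\cdot\reg|_G=p^d\reg|_G$. Evaluating at $s\in\Gamma_i\setminus\{1\}$ shows that $\pi(K_0(F)\reg)(s)$ is $p$ times a value of a virtual character. Since $\pi(K_0(F)\reg)=|\Gamma|\,\gamma(0)$, we get (3).
\end{proof}

For Morita equivalences we need to know more than the action on $K_0$. The next lemma adapts the rigidity argument of Huisgen-Zimmermann and Saor\'in \cite{HS}.

\begin{lemma}\label{rigid}
Let $P$ be a tilting complex over $A$, and let $b,b'\in V$ have the same stabilizer $G$. Then $\varphi_*P_b\cong P_{b'}$ for every $G$-equivariant $\kk$-algebra isomorphism $\varphi:\hat\cO_b\to\hat\cO_{b'}$.
\end{lemma}

\begin{proof}
Use translations to identify $\cB_b$ and $\cB_{b'}$ with $\cB=\kk[[V]]\#G$. Let $C\subset\kk[[V]]^G$ be the power series ring on a system of parameters. Then $\cB$ is finite and free over $C$. Denote reduction modulo the maximal ideal of $C$ by a bar.

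For perfect complexes $Q,Q'$ over $\cB$, the complex $\Hom^\bullet(Q,Q')$ is a bounded complex of finite free $C$-modules with reduction $\Hom^\bullet(\bar Q,\bar Q')$. By Nakayama's lemma, one of these has no cohomology in positive degrees if and only if the other has none. In that case $\Hom(Q,Q')\to\Hom(\bar Q,\bar Q')$ is surjective. So if $Q$ has no positive self-extensions, then neither does $\bar Q$, and $\bar Q\cong\bar Q'$ implies $Q\cong Q'$.

Now consider an algebraic family of perfect complexes over $\bar\cB$, none of which has positive self-extensions. The same argument, over the local rings of the base, shows that isomorphism classes are open in the base. So over a connected base all members are isomorphic. We apply this to two families.

First, twist $P_b$ by the $G$-equivariant automorphisms of $\kk[[V]]$. The reduction of a twist depends algebraically on a jet of the automorphism of fixed finite order. These jets form a connected group, an extension of $GL(V)^G$ by a connected unipotent group. Hence all the twists are isomorphic to $P_b$.

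Second, for $a\in V^G$ consider the automorphism $v\mapsto v+\omega(a,v)$ of $A(V)\#G$. It acts on $\Spec\cO$ as the translation by the Frobenius image of $a$. It respects the splittings of Lemma \ref{split}, by their uniqueness. Restrict $P$ to $A(V)\#G$, twist by these automorphisms, and complete at the origin. Let $a$ range over the connected variety of points with stabilizer exactly $G$. The resulting family consists of the complexes $P_{b''}$, where $b''$ runs over the points with stabilizer $G$. None of them has positive self-extensions, so $P_b\cong P_{b'}$.
\end{proof}

\begin{prop}\label{generic}
Let $F$ be a derived autoequivalence of $A$ of trivial type such that $K_0(F)$ preserves $\deg$ and $\det$. For every tilting complex $P$ over $A$ and every $b\in V$, the modules $h(FP)_b$ and $h(P)_b$ are isomorphic over $\hat Y_b^\circ$.
\end{prop}

\begin{proof}
In the proof of Theorem \ref{key}, the character attached to each $\Theta_b$ is now trivial. By \eqref{compl}, $h(FP)_{\psi(b)}$ and $\psi_*h(P)_b$ are isomorphic over $\hat Y^\circ_{\psi(b)}$. By Lemma \ref{rigid}, $\psi_*h(P)_b\cong h(P)_{\psi(b)}$. It remains to note that $\psi$ is surjective.
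\end{proof}

\section{The proof of the main result}

We use the following standard fact; see \cite[Theorem 4.1]{T2}. Every finitely generated subring of $\C$ admits homomorphisms to $\Fp$ for infinitely many $p$. Applying it to $R[1/r]$, we see that an element $r\in R$ killed by all homomorphisms from $R$ to prime finite fields is zero.

\begin{theorem}\label{necessary}
Let $F$ be a derived equivalence between symplectic reflection algebras of pairs $(V,\Gamma)$ and $(V',\Gamma')$, with parameters $c$ and $c'$. Then the pairs are linearly symplectically isomorphic. After identifying them and shifting $F$, the equivalence $F$ induces an element
$$\gamma=t_{\pi(x)}wg,\qquad x=K_0(F)1-1,\quad w\in W,\quad g\in N,$$
and $\gamma(c)=c'$.
\end{theorem}

\begin{proof}
Choose $R$ as in Lemma \ref{spread} and Proposition \ref{modp}. Take any homomorphism $R\to\Fp$, and let $\bar c,\bar c'$ be the reductions of the parameters. Let $U$ and $U'$ be equivalences from the zero parameters to $\bar c$ and $\bar c'$ given by Proposition \ref{modp}. Put
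$$F_0=U'^{-1}F_\kk U.$$
Lemma \ref{lift} applied to $F_0$ shows that the two pairs are isomorphic. We identify them once and for all, and enlarge $R$ accordingly.

Again take any homomorphism $R\to\Fp$, and let $\sigma$ be the type of $F_0$. Apply Theorem \ref{key} to $F_0g_\sigma^{-1}$. It shows that $K_0(F)=K_0(F_\kk)$ preserves degrees up to a sign, which we remove by a shift. It also shows that $F_0$ induces an element $\gamma_0$ with linear part $wg_\sigma$, $w\in W$, which fixes $0$ modulo $p$.

The equivalences $U$ and $U'$ induce translations $t_\xi$ and $t_{\xi'}$ taking $0$ to $\bar c$ and $\bar c'$ modulo $p$. Therefore $F$ induces $\gamma=t_{\xi'}\gamma_0t_{-\xi}$, and $\gamma(\bar c)=\bar c'$. Evaluating at $\pi(1)$ gives
\begin{equation}\label{form}
\gamma=t_{\pi(x)}wg_\sigma .
\end{equation}
The element $\gamma$ is determined by $K_0(F)$, so it does not depend on the homomorphism $R\to\Fp$. The coordinates of $\gamma(c)-c'$ lie in $R$ and vanish under all such homomorphisms. Hence $\gamma(c)=c'$.
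\end{proof}

For the converse we recall two more results of Losev. For every $w\in W$ there is a filtered isomorphism $B_c\to B_{wc}$ which is the identity on associated graded algebras and respects the parity of degrees; see \cite[Section 3]{L2} and \cite[Section 2.3]{L3}. Also, $H_c$ is simple for $c$ outside a countable union of hypersurfaces \cite[Theorem 4.2.1]{L1}. By generic freeness, applied to the family $H_c/H_ceH_c$, the spherical parameters therefore contain a dense Zariski open subset of $\cC$.

\begin{lemma}\label{standard}
For every $c\in\cC$, $\xi\in\Lambda$ and $w\in W$, there is a derived equivalence from $H_c$ to $H_{wc+\xi}$ which induces $t_\xi w$ and is a composition of equivalences with Harish-Chandra cohomology.
\end{lemma}

\begin{proof}
By Proposition \ref{transl} we may assume that $\xi=0$. By \eqref{span}, the lattice $\Lambda\cap w^{-1}\Lambda$ has finite index in $\Lambda$, so it is Zariski dense. Choose $\eta$ in it so that $c_1=c+\eta$ and $wc_1$ are spherical, and so that $c_1$ has trivial stabilizer in the finite group of transformations $WN$.

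The isomorphism $B_{c_1}\cong B_{wc_1}$ defines an invertible Harish-Chandra bimodule
$$M=H_{wc_1}e\otimes_{B_{c_1}}eH_{c_1}.$$
We have $K_0(M)1=1$. By Theorem \ref{necessary}, $M$ induces an element of $WN$ taking $c_1$ to $wc_1$. This element must be $w$. Composing $M$ with the translations by $\eta$ and $-w\eta$ gives an equivalence inducing $t_{-w\eta}wt_\eta=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion and part (1) follow from Theorem \ref{necessary} and Lemma \ref{standard}.

We prove (2). The ``if'' direction is clear. Let $F$ be a Morita equivalence from $H_c$ to $H_{c'}$. A nonzero projective module has positive degree, so $F$ induces an element $\gamma$ as in Theorem \ref{necessary}, with no shift.

\emph{Step 1: the candidates.} Consider the finitely many $\sigma$ for which $\gamma$ has the form \eqref{form}. For each of them, Lemma \ref{standard} gives a derived equivalence
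$$T^\sigma=T_r\cdots T_1\,g_\sigma$$
from $H_c$ to $H_{c'}$ which induces $\gamma$, where each $T_j$ has Harish-Chandra cohomology. The classes $K_0(F)1$ and $K_0(T^\sigma)1$ have the same restriction to each $\Gamma_i$. So their determinants differ by a character $\chi$ that is trivial on $S$. The twist $s\mapsto\chi(s)s$ is an automorphism of $H_{c'}$ and defines a Harish-Chandra bimodule. Including this twist or its inverse among the $T_j$, we arrange that
\begin{equation}\label{dets}
\det K_0(T^\sigma)1=\det K_0(F)1.
\end{equation}
Put
$$M^\sigma=h(T_r)\otimes\dots\otimes h(T_1),\qquad D^\sigma=\Hom_{H_{c'}}(M^\sigma,H_{c'}).$$
Then $D^\sigma$ is a Harish-Chandra $H_{g_\sigma c}$-$H_{c'}$-bimodule. It suffices to show that some $D^\sigma$ is invertible, because its inverse is its dual and so is also Harish-Chandra.

\emph{Step 2: reduction modulo $p$.} Choose a ring $R$ that works in Proposition \ref{modp}, and in Lemma \ref{spread} for $F$ and for all the $T_j$, $M^\sigma$ and $D^\sigma$. Fix one homomorphism $R\to\Fp$. Define $U$, $U'$ and $F_0$ as in the proof of Theorem \ref{necessary}, and let $\sigma$ be the type of $F_0$. By \eqref{form}, it is one of the $\sigma$ of Step 1. Write $T,M,D$ for $T^\sigma,M^\sigma,D^\sigma$, and put $T_0=U'^{-1}T_\kk U$.

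The equivalences $U$, $U'$ and $(T_j)_\kk$ preserve symbols. By Lemma \ref{symb}, $T_0$ has type $\sigma$, so $F_0T_0^{-1}$ has trivial type. By Theorem \ref{key}(1) and \eqref{Tx}, both $K_0(F)$ and $K_0(T)$ transform determinants by a rule of the form
$$\det y\mapsto\sigma(\det y)\cdot\nu^{\deg y},\qquad\nu\in\Gamma^*.$$
By \eqref{dets}, the character $\nu$ is the same for both. So $K_0(FT^{-1})$ preserves $\deg$ and $\det$. By \eqref{Tx}, the same is true of $K_0(F_0T_0^{-1})$. Thus Proposition \ref{generic} applies to $F_0T_0^{-1}$.

\emph{Step 3: invertibility.} Write $H=H_{\bar c}$ and $H'=H_{\bar c'}$, over $\kk$. Identify their centers with $\cO^\Gamma$ by means of $U$ and $U'$. These identifications preserve symbols, and $\Sym(V)\#\Gamma$ is a maximal Cohen--Macaulay module over $\cO^\Gamma$. Hence $H$ and $H'$ are maximal Cohen--Macaulay, and in particular reflexive, over their centers. They are Azumaya over $Y^\circ$. The same holds for the intermediate algebras in the composition $T_\kk$. Each $(T_j)_\kk$ is therefore a shifted invertible bimodule over $Y^\circ$. So $M_\kk$ agrees with $h(T_\kk)$ over $Y^\circ$ and is invertible there.

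Let $P=U^{-1}(H)$ and $P'=U'^{-1}(H')$. These are tilting complexes over $A$. As left $H'$-modules,
$$F_\kk=\Hom(P',F_0P),\qquad h(T_\kk)=\bigoplus_j\Hom(P',T_0P[j]).$$
Over $Y^\circ$ these are the sheaves of homomorphisms from $h(P')$ to $h(F_0P)$ and to $h(T_0P)$. Apply Proposition \ref{generic} to the tilting complex $T_0P$. We find that the left $H'$-modules $F_\kk$ and $M_\kk$ are isomorphic over $\hat Y_b^\circ$, for every $b$.

Since $H'$ is reflexive and $Y\setminus Y^\circ$ has codimension at least two, homomorphisms into $H'$ are determined on the regular locus. So $D_\kk=\Hom_{H'}(M_\kk,H')$ and $\Hom_{H'}(F_\kk,H')$ have isomorphic completions at every closed point of $Y$. Hence $D_\kk$ is a projective generator for right $H'$-modules. The map $H\to\End_{H'}(D_\kk)$ is a map of reflexive modules over the center which is an isomorphism over $Y^\circ$. So it is an isomorphism, and $D_\kk$ is invertible. By Lemma \ref{spread}(2), $D$ is invertible. This proves (2).

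For (3), it suffices to show that if $H_c$ is simple, then any derived equivalence $F$ from $H_c$ to $H_{c'}$ is a shifted Morita equivalence. Let $M$ and $M'$ be the top cohomology bimodules of $F$ and $F^{-1}$, in degrees $j$ and $j'$. The torsion submodule of the right $H_c$-module $M$ is finitely generated over $H_{c'}$. So it has a nonzero right annihilator, and it vanishes by simplicity. Thus $M$ is torsion free and has a nonzero homomorphism to $H_c$. By simplicity again, $M$ is a generator. Therefore
$$H^{j+j'}(F\otimes^L_{H_c}F^{-1})=M\otimes_{H_c}M'\ne0,$$
which forces $j'=-j$. Since $F^{-1}$ is the derived dual of $F$ over $H_c$, the complex $F$ is a projective module placed in degree $j$.
\end{proof}

\begin{remark}\label{finite}
Given $c$ and $c'$, only finitely many elements $t_\xi wg$ take $c$ to $c'$, because $\xi$ is determined by $wg$. For each of them there are finitely many choices of $\sigma$ and of the character $\chi$ in Step 1. This gives a finite list of bimodules $D^\sigma$, built from Losev's equivalences without reference to $F$. The algebras $H_c$ and $H_{c'}$ are Morita equivalent if and only if one bimodule on the list is invertible.
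\end{remark}

\section{Application to the isomorphism problem}

An isomorphism is a Morita equivalence which preserves the free module of rank one. Theorem \ref{iso} comes from imposing this condition in Theorem \ref{necessary}.

\begin{proof}[Proof of Theorem \ref{iso}]
The twist $s\mapsto\chi(s)s$ is an isomorphism $H_c\to H_{\chi c}$. Together with the isomorphisms given by $N$ and $W$, this proves both ``if'' statements.

Let $F$ be given by an isomorphism $H_c\to H_{c'}$. Then $K_0(F)\reg=\reg$. Write $\gamma=t_{\pi(x)}wg$ as in Theorem \ref{necessary}. Both $\gamma$ and $g$ fix the parameter $0$, so $t_{\pi(x)}w$ fixes it as well.

On $K(\Gamma_i)$, the element $t_{\pi(x)}w$ acts as an element of the extended affine Weyl group $\mathsf P\rtimes W(\Gamma_i)$ which fixes the regular representation. All multiplicities in the regular representation are positive, so $\reg/|\Gamma_i|$ is an interior point of the fundamental alcove. The stabilizer of this alcove is $\mathsf P/\mathsf Q=\Gamma_i^*$, acting by tensor products. So our element is the tensor product with a character of $\Gamma_i$. This character is the image of $1$, namely $(1+x)|_{\Gamma_i}$. Being a linear character, it equals its own determinant $(\det x)|_{\Gamma_i}$. Hence $t_{\pi(x)}w$ acts on $\cC$ as multiplication by $\chi=(\det x)^{-1}$, and $c'=\chi\cdot gc$.

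If $c,c'$ are spherical, an isomorphism $B_c\to B_{c'}$ gives a Morita equivalence $F$ from $H_c$ to $H_{c'}$ with $K_0(F)1=1$. Then $x=0$ in Theorem \ref{necessary}, so $c'=wgc$.
\end{proof}

\section{Rational Cherednik algebras}

Let $\Gamma$ be a finite Coxeter group with reflection representation $\fh$, and let $V=\fh\oplus\fh^*$. Then $S$ is the set of reflections. With $\kappa=-\frac12c|_S$, the algebra $\sH_\kappa=H_c$ has the relations
$$[y,x]=\langle y,x\rangle-\sum_{s\in S}\kappa(s)\langle y,\alpha_s\rangle\langle\alpha_s^\vee,x\rangle s,\qquad y\in\fh,\ x\in\fh^*.$$
The parameter $\kappa$ is called regular if the Hecke algebra of $\Gamma$ at $e^{2\pi i\kappa}$ is semisimple. In this case $\sH_\kappa$ is simple, and hence Morita equivalent to its spherical subalgebra \cite[Theorem 3.1]{BEG1}.

\begin{cor}\label{cox}
The algebras $\sH_\kappa$ and $\sH_{\kappa'}$ are derived equivalent if and only if $\kappa'-\varepsilon\cdot\sigma(\kappa)$ is integer valued for some character $\varepsilon:\Gamma\to\{\pm1\}$ and some automorphism $\sigma$ of the Coxeter graph. For regular parameters, the same condition characterizes Morita equivalence of these algebras, and of their spherical subalgebras.
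\end{cor}

\begin{proof}
We compute $\Wext$ in the coordinates $\kappa$. A virtual character of degree zero takes even values on involutions. Any choice of signs on the conjugacy classes of reflections defines a linear character. So $\Lambda$ is the lattice of integer valued functions $\kappa$.

Each $\Gamma_i$ has order two, and $W_i$ acts by $\kappa\mapsto-1-\kappa$ on the corresponding class. Finally, an automorphism of $\Gamma$ induced by $N$ preserves the character of $\fh$. So it comes from an orthogonal transformation of the real reflection representation, and it is a graph automorphism up to an inner one. Conversely, every graph automorphism is induced by $N$. Now apply parts (1) and (3) of Theorem \ref{main}.
\end{proof}

For regular parameters this is the statement of \cite[Conjecture 8.12]{BEG1}, except for the presence of $\sigma$. It cannot be omitted: in type $B_2$, exchanging the two values of $\kappa$ gives an isomorphic algebra.

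\begin{proof}[Proof of Theorem \ref{typeA}]
The statement on derived equivalence is a case of Corollary \ref{cox}. The aspherical values of $\kappa$ are the numbers $-i/l$ with $1\le i<l\le n$ \cite{BE}. If $\kappa$ is not among them, then neither is $-1-\kappa$. The isomorphism of spherical subalgebras for $\kappa$ and $-1-\kappa$, followed by the twist by the sign character, then gives a Morita equivalence between $\sH_\kappa$ and $\sH_{\kappa+1}$. Together with $\sH_\kappa\cong\sH_{-\kappa}$, this produces all the Morita equivalences in the theorem.

It remains to consider Morita equivalent algebras $\sH_\kappa$ and $\sH_{\kappa'}$, where $\kappa$ has denominator $l$ and $3\le l\le n$. Then $\kappa'$ has the same denominator. We may assume that $\kappa,\kappa'>0$, and we must show that $\kappa-\kappa'\in\Z$.

The group $N$ acts trivially on $\kappa$. By Theorem \ref{main}(2), there is an invertible Harish-Chandra $\sH_{\kappa'}$-$\sH_\kappa$-bimodule $M$. The adjoint actions of $\C[\fh]^{S_n}$ and $\C[\fh^*]^{S_n}$ on $M$ and on its inverse are locally nilpotent \cite[Section 5.4]{L1}. So $\Phi=M\otimes-$ is an equivalence between the categories $\cO_\kappa$ and $\cO_{\kappa'}$ of \cite{GGOR}.

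We localize to the configuration space $\fh^{\reg}/S_n$, as in \cite[Section 4]{Si}. There $M$ becomes a bimodule over differential operators which is supported on the diagonal. By Kashiwara's theorem, $\Phi$ becomes the tensor product over functions with a $D$-module $\mathcal V$. The standard module $\Delta_\kappa(\triv)$ localizes to the trivial connection, so $\mathcal V$ is the localization of $\Phi\Delta_\kappa(\triv)$. It is therefore a vector bundle with a flat connection. The same applies to $\Phi^{-1}$, so $\mathcal V$ has rank one.

For a positive parameter, the lowest Euler weight of a standard module is smallest for $\triv$ and largest for $\sgn$. Hence $\Delta_\kappa(\triv)$ is projective and $\Delta_{\kappa'}(\sgn)$ is simple \cite{GGOR}. Also, $\Delta_\kappa(\triv)$ is not simple, because $\kappa$ is a singular value \cite{DJO}. So $\Phi\Delta_\kappa(\triv)$ is a non-simple projective object of generic rank one. Projective objects have standard filtrations, and $\Delta(\tau)$ has generic rank $\dim\tau$. It follows that $\Phi\Delta_\kappa(\triv)\cong\Delta_{\kappa'}(\triv)$. Thus $\mathcal V$ is trivial.

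Consequently $\Delta_\kappa(\sgn)$ and $\Phi\Delta_\kappa(\sgn)$ have the same monodromy. A standard generator of the braid group acts on the first by $-e^{2\pi i\kappa}$. On the second it satisfies the Hecke relation $(T-1)(T+e^{2\pi i\kappa'})=0$. Since $l\ne2$, we have $-e^{2\pi i\kappa}\neq1$. Therefore $e^{2\pi i\kappa}=e^{2\pi i\kappa'}$, that is, $\kappa-\kappa'\in\Z$.
\end{proof}

\end{document}
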